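\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\sph}{\mathbb S}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\THL}{\mathbb T^2_{HL}}
\newcommand{\gen}{\mathrm g}
\newcommand{\cD}{\mathcal D}
\newcommand{\zb}{\bar z}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The least density of special Lagrangian cones in $\mathbb C^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

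\begin{abstract}
We prove that a closed minimal Legendrian surface in $\sph^5$ which is not totally geodesic has area at least $4\pi^2/\sqrt3$, with equality only for the Harvey--Lawson torus. Thus $\pi/\sqrt3$ is the least density of a singular point of a special Lagrangian $3$-fold. It also follows that the Montiel--Urbano conjecture holds for minimal Lagrangian tori in $\CP^2$. For tori, we combine the Cheng--Li--Yau comparison and Riesz-mean monotonicity with a parity law for the low spectrum. In genus at least two, a Chern class computation on the fourth symmetric product shows that the area is at least $8\pi$.
\end{abstract}
\maketitle

\section{Introduction}

The density of a minimal cone is the area of its link divided by that of a great sphere. Finding the least density of a nonflat cone in a given class is a basic problem, because the answer is the optimal threshold in Allard's regularity theorem \cite{Allard} for that class. For hypersurfaces it is the Solomon--Yau problem. In $\sph^3$ it was solved by Marques--Neves \cite{MN}, and a solution in all dimensions appears in the recent preprint \cite{OpenAI}. In higher codimension, explicit but non-sharp gaps go back to Cheng--Li--Yau \cite{CLY}; see Ge--Li \cite{GL} for recent work.

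We consider the problem for special Lagrangian cones in $\C^3$. These model the singularities of special Lagrangian $3$-folds in Calabi--Yau manifolds \cite{HL,Joyce}, and their links are, up to a unitary motion, the minimal Legendrian surfaces in $\sph^5$. The simplest nontrivial link is the Harvey--Lawson torus
\[
 \THL=\Big\{\tfrac1{\sqrt3}\big(e^{i\theta_1},e^{i\theta_2},e^{i\theta_3}\big):\theta_1+\theta_2+\theta_3=0\Big\},
 \qquad \Area(\THL)=\frac{4\pi^2}{\sqrt3}.
\]
There are many others, including tori of arbitrarily large spectral genus \cite{CMc} and surfaces of arbitrarily large genus \cite{HK}. To our knowledge, it was not known whether $\THL$ has the least area among them, even among tori.

Two earlier works are closest to ours. Haskins \cite{Haskins} applied the Cheng--Li--Yau comparison to minimal Legendrian tori and bounded their area from below in terms of the spectral genus. Wang--Xie \cite{WX} combined the same comparison with the monotonicity of a shifted Riesz mean, which turns finitely many known eigenvalues into a lower bound for the whole heat trace. Their estimate gives $\Area>2\pi^2$ for linearly full minimal tori in $\sph^5$, and a bound of about $5.7\pi$ in higher genus. The value to be reached here is $4\pi^2/\sqrt3\approx7.26\pi$.

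\begin{theorem}\label{thm:main}
Let $f:M^2\to\sph^5$ be a minimal Legendrian immersion of a closed connected surface. If $f$ is not totally geodesic, then
\[
 \Area(f)\geq\frac{4\pi^2}{\sqrt3}.
\]
Equality holds if and only if $f$ is an embedding onto a unitary image of $\THL$.
\end{theorem}

Minimal Legendrian spheres are totally geodesic, and flat minimal Legendrian tori cover $\THL$. Theorem~\ref{thm:main} therefore reduces to the following two gaps.

\begin{theorem}\label{thm:gaps}
Let $f:M^2\to\sph^5$ be a minimal Legendrian immersion of a closed connected surface of genus $\gen$.
\begin{enumerate}
\item[{\rm(1)}] If $\gen=1$ and the induced metric is not flat, then $\Area(f)>7.44\,\pi$.
\item[{\rm(2)}] If $\gen\geq2$, then $\Area(f)\geq8\pi$.
\end{enumerate}
\end{theorem}

Part (1) is proved by the method of Wang--Xie. The eigenvalues previously known on a nonflat torus fall one short of what that method needs. The missing one comes from a parity law: on a minimal Legendrian torus, the number of eigenvalues in $(0,2)$ is even. The parity is caused by a quaternionic symmetry of a Dirac operator built from the cubic differential. For part (2) we show that the same operator has a null section with four zeros. The obstruction to avoiding such a section is the number $\binom{\gen}{2}$, and each zero costs area $2\pi$ by the simplest case of the Pl\"ucker formula of Ferus--Leschke--Pedit--Pinkall \cite{FLPP}.

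The first application is the sharp regularity threshold.

\begin{corollary}\label{cor:density}
Let $V$ be a special Lagrangian integral current in a Calabi--Yau $3$-fold, and let $p$ be a singular point of its support away from the boundary. Then the density of $V$ at $p$ is at least $\pi/\sqrt3$. If it is at most $1.86$, then every tangent cone at $p$ is a unitary image of the cone over $\THL$.
\end{corollary}

The second concerns $\CP^2$ with holomorphic sectional curvature $4$. Montiel--Urbano \cite{MU} conjectured that the Clifford torus minimizes $\int(|H|^2+2)\,dA$ among Lagrangian tori; see also Ma--Mironov--Zuo \cite{MMZ}. The next statement confirms this when $H=0$. We do not treat non-minimal tori.

\begin{corollary}\label{cor:cp2}
A closed connected orientable minimal Lagrangian surface immersed in $\CP^2$ has area at least $4\pi^2/(3\sqrt3)$. Equality holds only for the Clifford torus.
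\end{corollary}

{\bf Plan of the paper.} Section~\ref{sec:prelim} recalls the two spectral inequalities we use, the structure equations, and the eigenfunctions coming from ambient symmetries. Section~\ref{sec:tori} proves the parity law and the gap for tori. Section~\ref{sec:genus} proves the gap in higher genus. Theorem~\ref{thm:main} and its corollaries are deduced in Section~\ref{sec:applications}. Appendix~\ref{sec:constants} contains the one numerical inequality needed.

\section{Spectral preliminaries for minimal Legendrian surfaces}\label{sec:prelim}

\subsection{Heat-trace comparison and Riesz-mean monotonicity}

All surfaces are closed and connected. We list the eigenvalues of $-\Delta$ with multiplicity as $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$, and put
\[
 Z_M(t)=\sum_je^{-t\lambda_j},\qquad R_2(\mu)=\sum_j(\mu-\lambda_j)_+^2 .
\]
Termwise integration gives
\begin{equation}\label{eq:laplace}
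 Z_M(t)=\frac{t^3}2\int_0^\infty e^{-t\mu}R_2(\mu)\,d\mu .
\end{equation}

\begin{theorem}\label{thm:tools}
Let $f:M^2\to\sph^N$ be a minimal immersion.
\begin{enumerate}
\item[{\rm(1)}] {\rm(Cheng--Li--Yau \cite{CLY})} For every $t>0$,
\[
 Z_M(t)\leq\frac{\Area(f)}{4\pi}Z_{\sph^2}(t),\qquad
 Z_{\sph^2}(t)=\sum_{\ell\geq0}(2\ell+1)e^{-t\ell(\ell+1)}.
\]
\item[{\rm(2)}] {\rm(\cite{ESH,HS}; see \cite[Theorem~2.3]{WX})} The function $R_2(\mu)/(\mu+1)^3$ is nondecreasing on $[0,\infty)$.
\item[{\rm(3)}] {\rm(El Soufi--Ilias \cite[Theorem~2.1]{ESI})} If $M$ is a torus and $\lambda_1=2$, then the induced metric is flat.
\end{enumerate}
\end{theorem}

\subsection{Structure equations}

The material of the rest of this section is standard; compare \cite{Haskins,Joyce}. Let $\ip{\cdot}{\cdot}$ be the Hermitian product of $\C^3$, linear in the first variable. An immersion $f:M^2\to\sph^5$ is Legendrian if $\ip{df}{f}=0$. In a conformal coordinate $z=x+iy$, write the induced metric as $2e^u|dz|^2$, so that
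\[
 dA=2e^u\,dx\,dy,\qquad \Delta=2e^{-u}\partial_z\partial_{\zb}.
\]
Then $(f,e^{-u/2}f_z,e^{-u/2}f_{\zb})$ is a unitary basis of $\C^3$. If $f$ is minimal, then $\Delta f=-2f$. Setting $Q=\ip{f_{zz}}{f_{\zb}}$ and differentiating the orthogonality relations, we get
\begin{equation}\label{eq:frame}
 f_{z\zb}=-e^uf,\qquad
 f_{zz}=u_zf_z+Qe^{-u}f_{\zb},\qquad
 f_{\zb\zb}=u_{\zb}f_{\zb}-\bar Qe^{-u}f_z .
\end{equation}
The compatibility conditions are
\begin{equation}\label{eq:gauss}
 Q_{\zb}=0,\qquad u_{z\zb}+e^u=|Q|^2e^{-2u}.
\end{equation}

By \eqref{eq:frame}, $e^{-u}\det(f,f_z,f_{\zb})$ is locally constant. So is $\det(f,e_1,e_2)$, where $e_1,e_2$ is a local orthonormal tangent frame. This unimodular constant changes sign when the orientation of the frame is reversed, and hence it orients $M$. Thus $M$ is a Riemann surface and $Q\,dz^3$ is a holomorphic cubic differential. It vanishes identically exactly when $f$ is totally geodesic, which is always the case in genus zero.

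On a torus $Q\not\equiv0$, since otherwise the Gauss curvature would be $1$. We then write $M=\C/\Gamma$ and choose the global coordinate $z$ so that $Q\equiv1$.

\begin{lemma}\label{lem:flat}
A flat minimal Legendrian torus is a covering of a unitary image of $\THL$.
\end{lemma}
\begin{proof}
Flatness means $u_{z\zb}=0$, so $u=0$ by \eqref{eq:gauss}. A solution of \eqref{eq:frame} on $\C$ with $u=0$ and $Q=1$ is determined by the unitary basis $(f,f_z,f_{\zb})$ at the origin. Any two solutions therefore differ by an element of $U(3)$. The universal covering of $\THL$ is one of them.
\end{proof}

\subsection{Eigenfunctions from ambient symmetries}

\begin{lemma}\label{lem:seeds}
On a nonflat minimal Legendrian torus, the eigenvalue $2$ has multiplicity at least $6$, and the eigenvalue $6$ has multiplicity at least $7$.
\end{lemma}
\begin{proof}
For $a\in\C^3$, let $\zeta=\ip fa$. The function $\operatorname{Re}\zeta$ has eigenvalue $2$. Suppose it vanishes identically, so that $\bar\zeta=-\zeta$. The second equation of \eqref{eq:frame} and the conjugate of the third then give
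\[
 \zeta_{zz}-u_z\zeta_z=e^{-u}\zeta_{\zb}=-e^{-u}\zeta_{\zb}.
\]
Hence $\zeta$ is holomorphic, so constant, so zero. Since $f,f_z,f_{\zb}$ span $\C^3$, we get $a=0$. This proves the first assertion.

For a traceless Hermitian matrix $A$, let $h_A=\ip{Af}f$. Computing the trace of $A$ in the unitary basis above, we find
\[
 (h_A)_{z\zb}=-2e^uh_A+\ip{Af_z}{f_z}+\ip{Af_{\zb}}{f_{\zb}}=-3e^uh_A,
\]
that is, $\Delta h_A=-6h_A$. The matrices $A$ form a real space of dimension $8$, so it suffices to show that the kernel of $A\mapsto h_A$ has dimension at most one.

If $h_A\equiv0$, then $\ip{Af}f=0$ and $\operatorname{Re}\ip{Af}{df}=0$. Thus $iAf$ is tangent to $f$ and defines a Killing field on $M$, which is nonzero if $A\neq0$. A Killing field on $\C/\Gamma$ is holomorphic, hence an infinitesimal translation. Two independent ones would force $u$ to be constant.
\end{proof}

\section{Heat trace estimates and the area gap for tori}\label{sec:tori}

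\subsection{A parity law for the low spectrum}

\begin{theorem}\label{thm:parity}
On a minimal Legendrian torus in $\sph^5$, the number of eigenvalues in the open interval $(0,2)$, counted with multiplicity, is even.
\end{theorem}
\begin{proof}
On smooth functions $\alpha:\C/\Gamma\to\C$, consider the Hermitian form
\[
 \mathcal Q(\alpha)=\int\big(e^u|\alpha_{\zb}|^2-e^{-u}|\alpha|^2\big)\,dx\,dy .
\]
We compute its index over $\C$ in two ways.

Integration by parts, together with $(\partial_z+u_z)\partial_{\zb}=\partial_{\zb}(\partial_z+u_z)-u_{z\zb}$, gives
\[
 \int e^u|\alpha_{\zb}|^2\,dx\,dy=\int\big(e^u|\alpha_z+u_z\alpha|^2+u_{z\zb}\,e^u|\alpha|^2\big)\,dx\,dy .
\]
Put $\omega=e^u\alpha$. Since $u_{z\zb}=e^{-2u}-e^u$, it follows that
\[
 \mathcal Q(\alpha)=\int\big(e^{-u}|\omega_z|^2-|\omega|^2\big)\,dx\,dy .
\]
We can write $\omega=\phi_{\zb}+\kappa$ in exactly one way, with $\kappa\in\C$ and with $\phi$ a complex function satisfying $\int\phi\,dA=0$. Then
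\[
 \mathcal Q(\alpha)=\frac18\int_M\big(|\Delta\phi|^2-2|\nabla\phi|^2\big)\,dA-|\kappa|^2\int dx\,dy .
\]
Expanding $\phi$ in eigenfunctions, we obtain
\begin{equation}\label{eq:index1}
 \operatorname{index}\mathcal Q=1+\#\{j:0<\lambda_j<2\}.
\end{equation}

Next, let $\mathcal A\alpha=-e^u\partial_z(e^u\alpha_{\zb})$. This operator is elliptic, and it is self-adjoint and nonnegative on $L^2(e^{-u}dx\,dy)$. In that inner product, $\mathcal Q$ is the form of $\mathcal A-1$. Its index is thus the number of eigenvalues of $\mathcal A$ in $[0,1)$. The kernel of $\mathcal A$ consists of the constants.

The antilinear operator $\mathcal J\alpha=e^u\partial_z\bar\alpha$ satisfies $\mathcal J^2=-\mathcal A$, and therefore commutes with $\mathcal A$. On the eigenspace of an eigenvalue $\sigma>0$, the map $\sigma^{-1/2}\mathcal J$ is antilinear with square $-1$. That eigenspace is a quaternionic vector space, so its complex dimension is even. Hence $\operatorname{index}\mathcal Q$ is odd, and \eqref{eq:index1} gives the result.
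\end{proof}

\begin{corollary}\label{cor:seeds}
A nonflat minimal Legendrian torus satisfies $\lambda_8\leq2$ and $\lambda_{15}\leq6$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:tools}(3), $\lambda_1<2$. By Theorem~\ref{thm:parity}, also $\lambda_2<2$. Now add the eigenvalues found in Lemma~\ref{lem:seeds}.
\end{proof}

\subsection{The heat-trace estimate}

The following is the argument of \cite[Theorem~3.1]{WX}, applied to two clusters of eigenvalues instead of one.

\begin{theorem}\label{thm:heat}
Let $f:M^2\to\sph^N$ be a minimal immersion with $\lambda_8\leq2$ and $\lambda_{15}\leq6$. Then, for every $t>0$,
\begin{equation}\label{eq:G}
 Z_M(t)\geq G(t):=1+8e^{-2t}+7e^{-6t}+\Big(\frac{11}3+\frac{59}{36\,t}\Big)e^{-11t}.
\end{equation}
\end{theorem}
\begin{proof}
By hypothesis,
\[
 R_2(\mu)\geq P(\mu):=\mu^2+8(\mu-2)_+^2+7(\mu-6)_+^2 .
\]
For $v\geq0$ we have $P(11+v)=944+236v+16v^2$. By Theorem~\ref{thm:tools}(2),
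\[
 R_2(11+v)\geq\frac{944}{12^3}(12+v)^3=944+236v+\frac{59}3v^2+\frac{59}{108}v^3 .
\]
Consequently, for all $\mu\geq0$,
\[
 R_2(\mu)\geq P(\mu)+\frac{11}3(\mu-11)_+^2+\frac{59}{108}(\mu-11)_+^3 .
\]
The transform in \eqref{eq:laplace} sends $(\mu-s)_+^2$ to $e^{-st}$ and $(\mu-s)_+^3$ to $3e^{-st}/t$. This yields \eqref{eq:G}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}(1)]
By Corollary~\ref{cor:seeds}, Theorem~\ref{thm:heat} applies. Together with Theorem~\ref{thm:tools}(1) and Lemma~\ref{lem:constants}, it gives
\[
 \Area(f)\geq4\pi\,\frac{G(1/3)}{Z_{\sph^2}(1/3)}>4\pi\cdot1.86=7.44\,\pi .\qedhere
\]
\end{proof}

\section{The area gap in higher genus}\label{sec:genus}

\subsection{A Dirac operator and the zeros of its null sections}

Let $T$ be the holomorphic tangent bundle of $M$, of degree $2-2\gen$, and let $K=T^{-1}$. A section of $T\oplus\bar T$ is locally $\psi=(\alpha\,\partial_z,\beta\,\partial_{\zb})$, and we put $|\psi|^2=e^u(|\alpha|^2+|\beta|^2)$. The coefficient $q=\bar Qe^{-u}$ is a section of $\bar K^2\otimes T$. Hence
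\[
 \cD(\alpha,\beta)=(\alpha_{\zb}+q\beta,\ \beta_z-\bar q\alpha)
\]
is a globally defined, complex linear, elliptic operator from $T\oplus\bar T$ to $(T\otimes\bar K)\oplus(\bar T\otimes K)$. On a torus, $\cD\psi=0$ implies $\mathcal A\alpha=\alpha$, with $\mathcal A$ as in the proof of Theorem~\ref{thm:parity}. All dimensions and ranks below are complex.

\begin{lemma}\label{lem:kernel}
We have $\dim\ker\cD\geq6$ and $\dim\coker\cD\geq6\gen$.
\end{lemma}
\begin{proof}
For $\zeta=\ip fa$, equations \eqref{eq:frame} say that $e^{-u}(\zeta_{\zb},\zeta_z)\in\ker\cD$. The kernel is also preserved by $(\alpha,\beta)\mapsto(\bar\beta,-\bar\alpha)$. With $\eta=\ip fb$, it therefore contains
\[
 e^{-u}\big((\zeta+\bar\eta)_{\zb},\ (\zeta-\bar\eta)_z\big),\qquad a,b\in\C^3 .
\]
If this section vanishes, then $\zeta+\bar\eta$ and $\zeta-\bar\eta$ are constant. They satisfy $\Delta\phi=-2\phi$, so both are zero, and $a=b=0$. Thus $\dim\ker\cD\geq6$. By Riemann--Roch, the index of $\cD$ is $2(\deg T+1-\gen)=6-6\gen$, which gives the second bound.
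\end{proof}

We say that $\psi$ vanishes on an effective divisor $D=\sum k_ip_i$ if $|\psi|=O(|z|^{k_i})$ in a coordinate centered at each $p_i$. The next lemma is the case of a single section in the quaternionic Pl\"ucker formula \cite{FLPP}. For the sections with $b=0$ above, it is a multiplicity bound of the kind proved by Li--Yau \cite{LY} and Montiel--Urbano \cite{MU}. We give a direct proof.

\begin{lemma}\label{lem:zeros}
If a nonzero $\psi\in\ker\cD$ vanishes on $D$, then $\Area(f)\geq2\pi\deg D$.
\end{lemma}
\begin{proof}
Locally put $w=|\alpha|^2+|\beta|^2$. The equation $\cD\psi=0$ gives
\[
 w_{\zb}=\alpha\,\overline{\alpha_z}+\bar\beta\,\beta_{\zb},\qquad
 \alpha_{z\zb}=-q_z\beta-|q|^2\alpha,\qquad
 \beta_{z\zb}=\overline{q_z}\,\alpha-|q|^2\beta .
\]
When the first identity is differentiated, the terms containing $q_z$ cancel, and
\[
 w_{z\zb}=|\alpha_z|^2+|\beta_{\zb}|^2-|q|^2w .
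\]
By Cauchy--Schwarz, $|w_{\zb}|^2\leq w(|\alpha_z|^2+|\beta_{\zb}|^2)$. Hence $(\log(w+\varepsilon))_{z\zb}\geq-|q|^2$ for every $\varepsilon>0$.

Letting $\varepsilon\downarrow0$, we see that on each coordinate disc $\log w$ is either identically $-\infty$ or the sum of a subharmonic function and a smooth one. The first alternative is excluded because $M$ is connected and $\psi\neq0$. By \eqref{eq:gauss},
\[
 (\log|\psi|^2)_{z\zb}\geq u_{z\zb}-|q|^2=-e^u
\]
in the sense of distributions. So $\Delta\log|\psi|^2+2$ is a nonnegative measure on $M$, of total mass $2\Area(f)$. Near $p_i$ we have $\log|\psi|^2\leq2k_i\log|z|+C$, so this measure gives $p_i$ mass at least $4\pi k_i$. Summing over $i$ proves the lemma.
\end{proof}

\subsection{A null section with four zeros}

Let $S=\Sym^4M$ be the compact complex $4$-fold of effective divisors of degree $4$. For $D\in S$, put $E_D=T(-D)$. It has negative degree when $\gen\geq2$, so the spaces $H^1(M,E_D)$ form a vector bundle $\mathcal H$ over $S$, of rank $3\gen+1$.

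\begin{lemma}\label{lem:chern}
For $\gen\geq2$, we have $\displaystyle\int_Sc_4(\mathcal H\oplus\bar{\mathcal H})=\binom{\gen}2$.
\end{lemma}
\begin{proof}
We use the following facts from \cite[Chapter~VIII, \S\S2--3]{ACGH}. Let $\xi\in H^2(S,\mathbb Z)$ be the class of the divisors containing a fixed point, and let $\theta$ be the pull-back of the theta class of the Jacobian. Then
\[
 \int_S\xi^4=1,\qquad \int_S\xi^3\theta=\gen,\qquad \int_S\xi^2\theta^2=\gen(\gen-1).
\]
For a line bundle $E$ of degree $d$ on $M$, the bundle $E^{[4]}$ over $S$ with fibre $H^0(M,E/E(-D))$ has total Chern class
\[
 c(E^{[4]})=(1-\xi)^{3-d+\gen}\exp\frac{\theta}{1-\xi}.
\]

Since $H^0(M,T)=0$, there is an exact sequence $0\to T^{[4]}\to\mathcal H\to H^1(M,T)\to0$ whose last term is a trivial bundle. Thus $c(\mathcal H)=c(T^{[4]})$, and the exponent above is $r=3\gen+1$. Conjugation replaces $(\xi,\theta)$ by $(-\xi,-\theta)$, so
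\[
 c(\mathcal H\oplus\bar{\mathcal H})=(1-\xi^2)^r\exp\frac{2\xi\theta}{1-\xi^2}
 =\sum_{k\geq0}\frac{(2\xi\theta)^k}{k!}(1-\xi^2)^{r-k}.
\]
The top-degree part is $\binom r2\xi^4-2(r-1)\xi^3\theta+2\xi^2\theta^2$. Its integral is
\[
 \frac{3\gen(3\gen+1)}2-6\gen^2+2\gen(\gen-1)=\frac{\gen(\gen-1)}2 .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:four}
If $\gen\geq2$, then some nonzero $\psi\in\ker\cD$ vanishes on a divisor of degree $4$.
\end{theorem}
\begin{proof}
The universal divisor in $S\times M$ makes the bundles $E_D$, and the canonical sections $s_D$ of $\mathcal O(D)$, depend holomorphically on $D$. Consider the Banach bundles over $S$ with fibres
\[
 \mathcal X_D=W^{1,4}(E_D\oplus\bar E_D),\qquad
 \mathcal Y_D=L^4\big((E_D\otimes\bar K)\oplus(\bar E_D\otimes K)\big).
\]
Let $\mathcal X,\mathcal Y$ be the corresponding spaces with $T$ in place of $E_D$, so that $\cD:\mathcal X\to\mathcal Y$. For $\tau\in[0,1]$, define $\cD_{D,\tau}:\mathcal X_D\to\mathcal Y_D$ by
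\[
 \cD_{D,\tau}(\alpha,\beta)=\Big(\alpha_{\zb}+\tau q\,\frac{\bar s_D}{s_D}\,\beta,\ \ \beta_z-\tau\bar q\,\frac{s_D}{\bar s_D}\,\alpha\Big).
\]
The coefficient $\bar s_D/s_D$ has modulus one away from $D$. By dominated convergence, it depends continuously on $D$ in $L^4$. Since $W^{1,4}$ embeds compactly in $C^0$, the operators $\cD_{D,\tau}$ form a norm-continuous family of Fredholm operators.

Let $m_D$ denote multiplication by $(s_D,\bar s_D)$, both as a map $\mathcal X_D\to\mathcal X$ and as a map $\mathcal Y_D\to\mathcal Y$. Then
\begin{equation}\label{eq:intertwine}
 \cD\circ m_D=m_D\circ\cD_{D,1}.
\end{equation}
If $\cD_{D,1}$ has a nonzero kernel element, then its image under $m_D$ is a nonzero element of $\ker\cD$. This element is smooth by elliptic regularity and is bounded by $C|s_D|$, so the theorem follows.

Suppose instead that $\cD_{D,1}$ is injective for every $D$. Its cokernels then form a complex vector bundle $\mathcal C$ over $S$. At $\tau=0$ the operators are also injective, with cokernel bundle $\mathcal H\oplus\bar{\mathcal H}$. The index of a continuous Fredholm family, as an element of $K(S)$, is invariant under homotopy \cite[Appendix]{Atiyah}. Hence $\mathcal C$ has rank $6\gen+2$, and by Lemma~\ref{lem:chern},
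\begin{equation}\label{eq:c4}
 \int_Sc_4(\mathcal C)=\binom{\gen}2\neq0 .
\end{equation}

On the other hand, by \eqref{eq:intertwine} the maps $m_D$ induce a continuous bundle map from $\mathcal C$ to the trivial bundle $S\times\coker\cD$. It is surjective on each fibre, because $m_D(\mathcal Y_D)$ is dense in $\mathcal Y$ and $\coker\cD$ is finite dimensional. By Lemma~\ref{lem:kernel}, its kernel has rank at most $2$. So $\mathcal C$ is the direct sum of a trivial bundle and a bundle of rank at most $2$. This gives $c_4(\mathcal C)=0$, contradicting \eqref{eq:c4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gaps}(2)]
Apply Lemma~\ref{lem:zeros} to the section given by Theorem~\ref{thm:four}.
\end{proof}

\begin{remark}
Lemma~\ref{lem:chern} is an analogue of Cayley's count of the quadrisecant lines of a space curve. The polynomial $\binom{\gen}2$ vanishes exactly at $\gen=0$ and $\gen=1$, in agreement with the fact that the great sphere and $\THL$ have area less than $8\pi$. We do not know whether a nonflat minimal Legendrian torus can have area between $7.44\,\pi$ and $8\pi$.
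\end{remark}

\section{The least area and its applications}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:prelim}, $M$ is orientable and has genus at least one. If $M$ is a flat torus, Lemma~\ref{lem:flat} shows that $\Area(f)$ is $4\pi^2/\sqrt3$ times the degree of a covering of $\THL$. In every other case, Theorem~\ref{thm:gaps} gives $\Area(f)>7.44\,\pi>4\pi^2/\sqrt3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
Suppose that the density $\Theta$ at $p$ is at most $1.86$, and let $C$ be a tangent cone at $p$. It is a special Lagrangian integral cone in $\C^3$, and it is area-minimizing \cite{HL}.

At a point $y\neq0$ of its support, a tangent cone of $C$ is the product of a line and a two-dimensional area-minimizing cone. The latter is a sum of planes, so the density of $C$ at $y$ is an integer. It is at most $\Theta<2$, hence equal to one. By Allard's theorem \cite{Allard}, the link of $C$ is a smooth minimal Legendrian surface of multiplicity one, with area $4\pi\Theta\leq7.44\,\pi$. Each of its components has area at least $4\pi$, so it is connected.

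If the link were a great sphere, then $\Theta=1$, and $p$ would be regular by Allard's theorem. By Theorem~\ref{thm:gaps} and Lemma~\ref{lem:flat}, the link is therefore a unitary image of $\THL$, and $\Theta=\pi/\sqrt3$. Since $\pi/\sqrt3<1.86$, both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cp2}]
Let $L$ be the surface. Locally it has horizontal lifts $f$ under the Hopf projection $\sph^5\to\CP^2$. These are isometric minimal Legendrian immersions, unique up to a constant phase. For a positively oriented orthonormal frame, $\det(f,e_1,e_2)$ is constant, and we choose the phase so that it equals $1$. Two such lifts differ by a cube root of unity. They therefore define a minimal Legendrian immersion $f:M\to\sph^5$ of a connected covering $M$ of $L$, of degree $1$ or $3$.

If $f$ is totally geodesic, then $L$ is an orientable covering of $\mathbb{RP}^2$, and its area is $4\pi>4\pi^2/(3\sqrt3)$. Otherwise Theorem~\ref{thm:main} gives
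\[
 3\Area(L)\geq\Area(f)\geq\frac{4\pi^2}{\sqrt3}.
\]
Equality forces the degree to be $3$ and $f$ to be an embedding onto a unitary image of $\THL$. Then $L$ is congruent to $\THL/\mathbb Z_3$, which is the Clifford torus.
\end{proof}

\appendix
\section{The explicit constant}\label{sec:constants}

\begin{lemma}\label{lem:constants}
The function $G$ in \eqref{eq:G} satisfies $G(1/3)>1.86\,Z_{\sph^2}(1/3)$.
\end{lemma}
\begin{proof}
We use the bounds
\begin{gather*}
 0.5134<e^{-2/3}<0.5135,\qquad 0.1353<e^{-2}<0.1354,\qquad e^{-11/3}>0.0255,\\
 7e^{-4}<0.1283,\qquad 9e^{-20/3}<0.0115,\qquad 11e^{-10}<0.0005 .
\end{gather*}
The first line gives
\[
 G(1/3)>1+8(0.5134)+7(0.1353)+\tfrac{103}{12}(0.0255)>6.27 .
\]
In the series for $Z_{\sph^2}(1/3)$, the ratio of consecutive terms is less than $1/2$ from $\ell=5$ on. Those terms therefore sum to less than $0.001$, and
\[
 Z_{\sph^2}(1/3)<1+1.5405+0.6770+0.1283+0.0115+0.001<3.36 .
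\]
Finally, $1.86\times3.36=6.2496<6.27$.
\end{proof}

\end{document}
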